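\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}\newcommand{\fl}{\mathfrak l}\newcommand{\fn}{\mathfrak n}
\newcommand{\fk}{\mathfrak k}\newcommand{\fz}{\mathfrak z}\newcommand{\fw}{\mathfrak w}
\newcommand{\su}{\mathsf u}\newcommand{\cD}{\mathcal D}\newcommand{\cN}{\mathcal N}
\newcommand{\ve}{\varepsilon}\newcommand{\bs}{\backslash}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\SL}{SL}

\title[Lifting polynomial equidistribution]{Polynomial equidistribution of unipotent orbits lifts through the unipotent radical}
\author{Claude}
\date{Autonomous unpublished manuscript}

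\begin{document}

\begin{abstract}
Let $G=L\ltimes N$, with $L$ semisimple without compact factors and $N$ an arbitrary unipotent group, and let $\Gamma$ be an arithmetic lattice in $G$. Consider an ergodic unipotent flow on $\Gamma\bs G$ whose toral factor, if any, is Diophantine. We prove that an orbit segment equidistributes with a polynomial rate whenever its projection to the semisimple quotient does, unless an explicit obstruction occurs in $G/[N,N]$. This reduces the polynomial form of Ratner's equidistribution theorem for these flows to the semisimple case, and proves it when $L=\SL(2,\R)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Ratner's theorems \cite{Ra1,Ra2} describe the limiting distribution of every orbit of a unipotent flow, but give no rate of convergence. Polynomial rates are known for nilmanifolds, by Green and Tao \cite{GT}, and for a growing list of semisimple groups. That list begins with the horocycle flow \cite{Bu,St1} and includes the work of Lindenstrauss, Mohammadi, Wang and Yang \cite{LMW,Ya,LMWY,LMY} and of Lin \cite{Li}.

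Less is known for groups $L\ltimes N$ with both a semisimple and a unipotent part. Str\"ombergsson \cite{St2} treated $\SL(2,\R)\ltimes\R^2$; see also \cite{BV,Vi}. Str\"ombergsson, S\"odergren and Vishe \cite{SSV}, extending \cite{SV}, used the circle method to treat the unipotent flow of the Levi factor in $\SL(2,\R)\ltimes(\R^2)^k$. Kim \cite{Ki} and Lin \cite{Li} considered expanding translates for certain irreducible abelian radicals, and Katz \cite{Ka} considered direct products with nilflows. In these results the radical is abelian or a direct factor, and the orbits project to horospheres of $L$.

Here we remove these restrictions. For every radical and every unipotent direction, we show that the only new obstruction to polynomial equidistribution is of the kind found in \cite{SSV}.

\vspace{5pt}

We first fix the setting. Let $\mathbf G=\mathbf L\ltimes\mathbf N$ be a connected linear algebraic $\Q$-group, with $\mathbf L\ne1$ semisimple and $\mathbf N$ unipotent. Put $L=\mathbf L(\R)^\circ$, $N=\mathbf N(\R)$ and $G=L\ltimes N$, and assume that $L$ has no compact factors. Let $\Gamma\subset G\cap\mathbf G(\Q)$ be an arithmetic lattice, with image $\Gamma_L$ in $L$. Set
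\[
X=\Gamma\bs G,\qquad Y=\Gamma_L\bs L,\qquad \pi:X\to Y,
\]
and let $\mu,\mu_Y$ be the invariant probability measures. Let $u_t=\exp(t\su)$ be a unipotent one-parameter subgroup of $G$, and let $E$ be the $\fl$-component of $\su$. We assume:
\begin{itemize}
\item[(H1)] $E$ has a non-zero component in each $\Q$-simple factor of $\fl$.
\item[(H2)] For some $A$, we have $|\chi(u_1)|\gg\|\chi\|^{-A}$ for all non-zero continuous homomorphisms $\chi:G\to\R$ with $\chi(\Gamma)\subset\Z$.
\end{itemize}
Condition (H1) says that the flow on $Y$ is ergodic, and we call such nilpotent elements $E$ \emph{ergodic}. Condition (H2) is empty when $G$ is perfect. If either condition fails, no orbit equidistributes with a polynomial rate.

Fix a left invariant Riemannian metric on $G$, and let $\|F\|_{\rm Lip}$ be the supremum norm of $F$ plus its Lipschitz constant. Define
\[
\cD_X(x,T)=\sup_{\|F\|_{\rm Lip}\le1}\biggl|\frac1T\int_0^TF(xu_t)\,dt-\int_XF\,d\mu\biggr|,
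\]
and define $\cD_Y$ in the same way.

Let $V$ run through the finitely many non-trivial $\Q$-irreducible representations of $\mathbf L$ occurring in $\fn/[\fn,\fn]$, up to isomorphism. Fix a $\Gamma_L$-invariant rational lattice $V_\Z$ in each. A \emph{horizontal map} is a homomorphism $q:G\to L\ltimes V$ which is the identity on $L$, maps $N$ onto $V$, and maps $\Gamma$ into $\Gamma_L\ltimes V_\Z$. Let $\|q\|$ be the norm of its differential on $\fn$. Writing $\mathsf v(lv)=v$ for $l\in L$ and $v\in V$, put, for $x=\Gamma g$,
\begin{gather*}
S_{x,q}(T)=\min_{\xi\in V_\Z}\ \max_{0\le t\le T}\bigl|\mathsf v\bigl(\xi\,q(gu_t)\bigr)\bigr|,\\
R_x(T)=\min\Bigl(T,\ \inf_q\bigl(\|q\|+S_{x,q}(T)\bigr)\Bigr).
\end{gather*}
Thus $S_{x,q}(T)$ measures how far the image of the orbit drifts from the zero section of a torus bundle over $Y$. For $\SL(2,\R)\ltimes(\R^2)^k$ it is comparable to the quantity $S_{g,\boldsymbol q}(T)$ of \cite{SSV}.

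\begin{thm}\label{main}
Assume \textup{(H1)} and \textup{(H2)}. There exist $C,\kappa>0$ such that for all $x\in X$ and $T\ge1$,
\[
\cD_X(x,T)\le C\Bigl(\cD_Y(\pi(x),T)+R_x(T)^{-1}\Bigr)^{\kappa}.
\]
\end{thm}

The theorem assumes nothing about other orbits in $Y$, and both terms on the right are needed. For the first this is clear. For the second, note that if $\|q\|+S_{x,q}(T)\le R$, then the image of the orbit stays within $O(R/T)$ of a submanifold of positive codimension and volume $R^{O(1)}$.

Our proof is by contradiction and does not produce a value of $\kappa$. In particular it does not recover the exponent $\frac14-\ve$ in the situation of \cite{SSV}.

Every polynomial equidistribution theorem on $Y$ now extends to $X$. We give three instances, always under (H1) and (H2).

\begin{cor}\label{cor1}
Let $L=\SL(2,\R)$ and $E=\bigl(\begin{smallmatrix}0&1\\0&0\end{smallmatrix}\bigr)$. Let $\mathcal Y$ be the cuspidal height function on $Y$, with $\mathcal Y\equiv1$ if $Y$ is compact, and put $\mathrm a_T=\operatorname{diag}(T^{1/2},T^{-1/2})$. Then there is $\kappa>0$ such that for all $x\in X$ and $T\ge1$,
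\[
\cD_X(x,T)\ll\bigl(T^{-1}\mathcal Y(\pi(x)\mathrm a_T)+R_x(T)^{-1}\bigr)^\kappa .
\]
\end{cor}

This includes the ergodic unipotent flows on the spaces of \cite{SSV} which are not conjugate into $\SL(2,\R)$. It also includes non-abelian radicals, such as those of the Jacobi groups.

\begin{cor}\label{cor2}
Let $L$ be quasi-split of absolute rank $2$, and let $E$ be regular. There are $A,\kappa>0$ such that for all sufficiently large $R$, all $T\ge R^A$ and all $x\in X$, one of the following holds:
\begin{enumerate}
\item $\cD_X(x,T)\le R^{-\kappa}$;
\item $\|q\|+S_{x,q}(T)\le R$ for some horizontal map $q$;
\item the orbit of $\pi(x)$ satisfies alternative \textup{(2)} or \textup{(3)} of \cite[Theorem 1.2]{LMWY}, that is, it stays near translates of a periodic orbit of volume $R^{O(1)}$ of the principal $\SL_2$ or of a horospherical subgroup.
\end{enumerate}
\end{cor}

\begin{cor}\label{cor3}
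For arbitrary $L$ there is $\kappa>0$ such that for almost every $y\in Y$, for \emph{every} $x\in\pi^{-1}(y)$ and all $T\ge1$, we have $\cD_X(x,T)\ll_yR_x(T)^{-\kappa}$.
\end{cor}

The proof is arranged as follows. Section \ref{init} sets up vertical characters, as in \cite{GT}, and proves decay of their matrix coefficients by Mautner's argument, as in \cite{HM}. In Section \ref{sparsesec} we apply Bessel's inequality at many scales. This shows that the badly distributed orbits above a typical orbit in $Y$ form very few clusters, and it reduces the problem to a torus bundle with irreducible fibre. The clustering plays the role of granulation in \cite{BFLM}, but needs no sum-product or projection theorem.

In Section \ref{extra} we combine Ratner's shearing of nearby orbits with a simple low-degree test (compare \cite{AS}) to pass from the flow to subgroups of its centralizer. The idea of moving through centralizers comes from Witte's work on isomorphism rigidity \cite{Wi}. Two such steps lead to a horospherical subgroup, for which Section \ref{horo} shows that the clusters are torsion. Section \ref{final} concludes with the linearization method of Dani and Margulis \cite{DM}.

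\section{Some notation}

\subsection{Asymptotic language}
Suppose that Theorem \ref{main} is false. For each $j\in\Z^+$ choose $x,T$ violating it with $C=j$ and $\kappa=1/j$, and put $Q=(\cD_Y(\pi(x),T)+R_x(T)^{-1})^{-1}$. Since $\cD_X\le2$, we have $Q\to\infty$. Fix a non-principal ultrafilter on $\Z^+$. From now on objects depend on $j$ unless they are called \emph{fixed}, and statements are to hold for a set of $j$ in the ultrafilter. The data of the theorem, the constants $c,C,\ve,\eta>0$ and all implied constants are fixed.

A number $a\ge0$ is \emph{moderate} if $a\le Q^\ve$ for every $\ve$, and \emph{large} otherwise. It is \emph{negligible} if $a\le Q^{-c}$ for some $c$, and \emph{appreciable} otherwise. We write $a\approx b$ if $|a-b|$ is negligible, and $a\lesssim b$ if $a/b$ is moderate. These words apply to vectors and matrices through their norms. A function is moderate if its Lipschitz norm is. It is \emph{moderately smooth} if each left invariant derivative of fixed order has moderate supremum. We use two principles throughout.
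\begin{itemize}
\item[(P1)] If a quantity is negligible (or moderate) at every point of a set, then so is its supremum over the set. To see this, choose a nearly extremal point for each $j$.
\item[(P2)] Consider a property of $R\ge1$ which makes sense for each $j$ separately. If it holds for all large $R\le Q^c$, then it holds for some moderate $R$. If it holds for all moderate $R$, then it holds up to some large $R$. To see this, look at the threshold where it changes.
\end{itemize}

For probability measures, $\nu\approx\nu'$ means that $\nu(F)\approx\nu'(F)$ for all moderate $F$. By (P1) this then holds whenever $\|F\|_{\rm Lip}\le Q^c$, for some $c$. We write $\nu g$ for the right translate of $\nu$, and $(gF)(p)=F(pg)$. We call $\nu$ \emph{admissible} if $\pi_*\nu\approx\mu_Y$.

The symbol $B^+$ denotes a neighbourhood of $B$ of negligible radius, which may change from line to line. A measure $\nu$ \emph{charges} $B$ if some $\nu(B^+)$ is appreciable. This is unchanged on replacing $\nu$ by $\nu'\approx\nu$. A set is \emph{thin} if $\mu$ does not charge it.

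Let $\nu_0$ be the uniform measure on $\{xu_t:0\le t\le T\}$. Our assumption gives
\begin{equation}\label{ass}
\nu_0\text{ is admissible},\quad\nu_0\not\approx\mu,\quad T\ge Q,\quad \|q\|+S_{x,q}(T)\ge Q\ \text{ for all }q.
\end{equation}

\subsection{Standard facts}
Write $e(z)=e^{2\pi iz}$.
\begin{itemize}
\item[(F1)] A polynomial of bounded degree which is at most $b$ in size on a proportion $\alpha$ of a box is $O(\alpha^{-C}b)$ on the whole box (Remez). Its derivative along a side of length $S$ is then $O(\alpha^{-C}b/S)$ (Markov).
\item[(F2)] Let $Y_R=\{\Gamma_Ll:\|l\|\le R\}$. By reduction theory $\mu_Y(Y\setminus Y_R)\ll R^{-c}$, and the injectivity radius on $Y_R$ is $\gg R^{-C}$.
\item[(F3)] For a fixed ergodic $E$, the flow $\exp(tE)$ mixes Lipschitz functions at a polynomial rate on $Y$ and on each fixed finite cover. This follows from the strong spectral gap; see \cite[\S3]{KM} and \cite[Introduction]{KS}.
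\item[(F4)] Let $\Omega\subset L$ be a ball of bounded radius with moderate centre. Let $\varphi$ be a real matrix coefficient of a fixed finite-dimensional representation of $L$. If $\|\varphi\|$ is appreciable and $\delta$ is negligible, then $\{l\in\Omega:|\varphi(l)|\le\delta\}$ has negligible measure. If $\varphi$ is large modulo constants, then $\int e(\varphi)\psi\approx0$ for all moderately smooth $\psi$ supported in $\Omega$. These are the sublevel and van der Corput estimates \cite[Ch.~VIII]{Ste}, which are uniform in a finite-dimensional space of analytic functions.
\item[(F5)] A rational linear map of moderate height has kernel and image of moderate height, and has a moderate inverse modulo its kernel (Cramer's rule).
\end{itemize}
Over $Y_R$, every $F$ with $\|F\|_{\rm Lip}\le1$ is within $1/R$ of a bounded combination of $R^{O(1)}$ bump functions not depending on $F$. So an $L^2$ bound for ergodic averages gives a bound for the mean discrepancy. In particular, (F3) implies
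\begin{equation}\label{meanY}
\int_Y\cD_Y(y,S)\,d\mu_Y(y)\ll S^{-c}.
\end{equation}

\subsection{Boxes and recurrence}
A \emph{graded subalgebra} is a fixed subalgebra $\fw=\fw_1\oplus\fw_2$ of nilpotent elements of $\fl$, with $[\fw,\fw]\subset\fw_2$ and $[\fw,\fw_2]=0$, together with a distinguished element which is homogeneous, central and ergodic. An example is $\fw=\fw_1=\R E$. Put
\[
\fw_S=\{\zeta_1+\zeta_2:\ \zeta_i\in\fw_i,\ |\zeta_i|\le S^i\},\qquad W_S=\exp\fw_S,\qquad W=\exp\fw .
\]
A \emph{lift} of $\fw$ is a moderate Lie homomorphism $\iota:\fw\to\fg$ which is a section of the projection to $\fl$. We also write $\iota$ for the corresponding map $W\to G$. Scales $S$ are always powers of $2$, not exceeding $Q$.

A point $p$ \emph{returns to $B$ up to scale $S_1$} if, for every $1\le S\le S_1$, we have $p\iota(w)\in B$ for an appreciable proportion of $w\in W_S$.

\begin{lem}\label{rec}
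Let $\nu$ be admissible, and suppose that $\nu\iota(w)-\nu$ has negligible total variation for $w\in W_{S_1}$. Let $\nu(B)$ be appreciable. Then there is $B'\subset B$ of appreciable measure, lying over $Y_R$ for a moderate $R$, whose points return to $B$ up to scale $S_1$.

If $\pi_*\nu=\mu_Y$, we may also arrange that for $p\in B'$ and large $S\le S_1$ the uniform measure on $\pi(p)W_S$ is $\approx\mu_Y$. If $\dim\fw=1$, we may arrange the same properties for the time intervals $[0,S]$.
\end{lem}

We call such a $B'$ a \emph{typical subset} of $B$.

\begin{proof}
Let $B_0$ be the set of points of $B$ whose return proportion at scale $S$ is less than $\alpha$. For small $c$ and $w_0\in W_{cS}$ we have $W_{cS}\subset w_0W_S$. Hence, for every $p$, the proportion of $w\in W_{cS}$ with $p\iota(w)\in B_0$ is $O(\alpha)$. For $[0,S]$, argue from the first such time instead. Integrating over $p$ gives $\nu(B_0)\ll\alpha$ for appreciable $\alpha$. There are only $O(\log Q)$ scales, so a suitable appreciable $\alpha$ works for all of them. Now use (F2).

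Finally, \eqref{meanY} for the distinguished element implies the same bound for boxes. Discard the points at which, at some scale, the discrepancy exceeds a suitable moderate multiple of its mean.
\end{proof}

\section{Some initial steps}\label{init}

\subsection{Vertical characters}
A connected subgroup $K\subset N$ is \emph{tame} if it is normal in $G$ and its Lie algebra $\fk$ is rational of moderate height. For tame $K\ne N$, let $Z/K$ be the centre of $N/K$. Then $Z$ is tame.

A \emph{vertical character modulo $K$} is a moderately smooth function $f$ with $|f|\le1$, of the following kind. It is supported over a ball $\Omega\subset L$ with moderate centre and radius at most $1$ which injects into $Y$, and
\begin{equation}\label{vert}
f(\Gamma nl\exp z)=e\bigl(\lambda(\Ad(l)z)\bigr)f(\Gamma nl)\qquad(n\in N,\ l\in\Omega,\ z\in\fz).
\end{equation}
Here $\lambda$ is a rational functional on $\fz$ of moderate height, and we require that the largest $L$-invariant subspace of $\ker\lambda$ be $\fk$. In particular $f$ is $K$-invariant and $\mu(f)=0$.

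Write $A_S^\zeta F=S^{-1}\int_0^S\exp(t\zeta)F\,dt$ and $A_S=A_S^\su$.

\begin{lem}\label{fourier}
Let $\Lambda(F)$ be either $|\nu(F)-\mu(F)|$ with $\nu$ admissible, or $\|A_SF-\mu(F)\|_2$ with $S$ large. Suppose that $\Lambda(F)$ is appreciable for some moderate $F$. Then there are a tame $K\neq N$ and a vertical character $f$ modulo $K$ such that $\Lambda(f)$ is appreciable, while $\Lambda\approx0$ on moderate functions invariant under a strictly larger tame subgroup.
\end{lem}

\begin{proof}
Choose a tame $K$ of maximal dimension such that $\Lambda(F)$ is appreciable for some moderate $K$-invariant $F$. By admissibility or (F3), $K\ne N$. After smoothing, cutting off the cusp and using a partition of unity with moderately many terms, we may assume that $F$ is moderately smooth and supported over a ball $\Omega$ as above.

Expand $z\mapsto F(\Gamma znl)$ in a Fourier series on the torus $Z/K(\Gamma\cap Z)$. The terms are moderately smooth and satisfy \eqref{vert}. By integration by parts, moderately many of them, with $\lambda$ of moderate height, approximate $F$ uniformly to any prescribed appreciable accuracy. So one term has appreciable $\Lambda$. The largest $L$-invariant subspace of its $\ker\lambda$ is the Lie algebra of a tame subgroup leaving the term invariant. By maximality this subgroup is $K$.
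\end{proof}

\subsection{Matrix coefficients}
In the next lemma we work modulo $K$, with the quotient norms. We put $|n|=|\log n|$.

\begin{lem}\label{decay}
Let $f$ be a vertical character modulo $K$.
\begin{enumerate}
\item[(a)] $\|A_S^\zeta f\|_2\approx0$ for every unit vector $\zeta\in\fn/\fk$ and large $S$.
\item[(b)] If $g\in G$ and $\Ad(g)$ is large on $\fn/\fk$, then $\langle gf,f\rangle\approx0$.
\item[(c)] If $(\fz/\fk)^L=0$, then $\langle nf,f\rangle\approx0$ for every large $n\in N/K$.
\end{enumerate}
\end{lem}

\begin{proof}
For $g$ as in (b), choose a negligible $\zeta_0\in\fn/\fk$ such that $\zeta_1=\Ad(g)\zeta_0$ is large. Then
\begin{equation}\label{maut}
\langle gf,f\rangle\approx\langle gA_1^{\zeta_0}f,f\rangle=\langle gf,A_1^{-\zeta_1}f\rangle .
\end{equation}
So (b) follows from (a).

Let $\fz_i$ be the upper central series of $\fn/\fk$. We prove (a) by induction on the least $i$ such that $\zeta$ is negligibly close to $\fz_i$. It is enough to treat $S=Q^\ve$ with $\ve$ small, so we may assume $\zeta\in\fz_i$.

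Put $\varphi_z(l)=\lambda(\Ad(l)z)$. The map $z\mapsto\varphi_z$ is injective on $\fz/\fk$, so $\|\varphi_z\|\gtrsim|z|$ by (F5). If $i=1$, then $|A_S^\zeta f|\ll\min(1,|S\varphi_\zeta(l)|^{-1})$, and (F4) applies. If $i>1$, then $\ad\zeta$ is appreciable on $\fn/\fk$ by (F5). Thus \eqref{maut} applies to $g=\exp(t\zeta)$ for every large $|t|$. Here $\zeta_1-\zeta_0\in\fz_{i-1}$, so $\langle gf,f\rangle\approx0$ by induction. Expanding the square gives (a).

In (c) we may assume, by (b), that $\Ad(n)$ is moderate on $\fn/\fk$. Then $n=\exp(z)n_0$, with $n_0$ moderate and $z\in\fz/\fk$ large. Hence $\langle nf,f\rangle=\int_\Omega e(\varphi_z)\psi$ with $\psi$ moderately smooth. The function $\varphi_z$ is constant only when $z$ is $L$-fixed. So $\varphi_z$ is large modulo constants by (F5), and (F4) applies.
\end{proof}

\begin{lem}\label{erg}
For large $S$ we have $\int_X\cD_X(p,S)\,d\mu(p)\approx0$.
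\end{lem}

\begin{proof}
As with \eqref{meanY}, it suffices to show that $\|A_SF-\mu(F)\|_2\approx0$ for moderate $F$. Otherwise Lemma \ref{fourier} gives $K$ and $f$ such that $\langle u_tf,f\rangle$ is appreciable for some large $t$. By Lemma \ref{decay}(b), $\ad\su\approx0$ on $\fn/\fk$.

If $L$ acts non-trivially on $N/K$, it does so on the abelianization. By (F5) there is then a moderate horizontal map $q$ with $K\subset\ker q$. On its target $V$, the map $\ad\su$ induces $E$, which is non-zero by (H1). This is a contradiction. Hence $G/K=L\times N/K$, and $\su-E$ is negligibly close to $\fz$. If $Z\ne N$, a non-zero integral character of $G/LZ$ of moderate norm contradicts (H2).

So $Z=N$, and $\lambda$ extends to a homomorphism $\chi:G\to\R$, a fixed multiple of which is integral on $\Gamma$. We have $f(\Gamma nl)=e(\chi(n))f_0(l)$, with $f_0$ a moderate function on the finite cover $(\Gamma\cap L)\bs L$ of $Y$. The contribution of the mean of $f_0$ to $\|A_Sf\|_2$ is negligible by (H2), and the rest is negligible by (F3). This is again a contradiction.
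\end{proof}

\section{Sparse sets, and reduction to a torus bundle}\label{sparsesec}

In Sections \ref{s41} and \ref{s42} we replace $G,N,X$ by their quotients by a tame $K\ne N$ with $(\fz/\fk)^L=0$. We also allow $\su$ to be any moderate vector above $E$.

\subsection{An application of Bessel's inequality}\label{s41}
Call $B\subset X$ \emph{sparse} if for every $\ve$ there is $\eta$ such that, for each $p\in X$, the set
\begin{equation}\label{sparse}
\bigl\{n\in N:\ |n|\le Q^\eta,\ \ |\Ad(n)\su-\su|\le Q^{-\ve},\ \ d(pn,B)\le Q^{-\ve}\bigr\}
\end{equation}
splits into moderately many parts, in each of which $|n^{-1}n'|$ is moderate. Subsets and negligible neighbourhoods of sparse sets are sparse.

Let $\Delta_S(p)$ be defined as $\cD_X(p,S)$, but using only $Z$-invariant test functions. It is $Z$-invariant, with Lipschitz norm $\lesssim S^C$.

\begin{lem}\label{bessel}
Let $\mathcal F$ consist of moderately many vertical characters, let $\alpha$ be appreciable, and let $S_1$ be large. Suppose that for all $p\in B$ and all large $S\le S_1$,
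\[
\Delta_S(p)\approx0\qquad\text{and}\qquad\max_{f\in\mathcal F}|A_Sf(p)|\ge\alpha .
\]
Then $B$ is sparse.
\end{lem}

\begin{proof}
Given $\ve$, let $S$ be a sufficiently small power of $Q$. On the $Q^{-\ve}$-neighbourhood of $B$ we then have $\max_f|A_Sf|\ge\alpha/2$, and $\Delta_S\le Q^{-c}$ for some $c$. Take $\eta$ much smaller than $c$ and $\ve$. By Lemma \ref{decay}(c) there is a moderate $D$ such that $|\langle nf,f\rangle|\le\alpha^2/20$ for $|n|>D$ and $f\in\mathcal F$.

Let $n_1,\dots,n_k$ lie in \eqref{sparse}, with $|n_i^{-1}n_{i'}|>D$ for $i\neq i'$, and with $|A_Sf(pn_i)|\ge\alpha/2$ for one and the same $f$. It suffices to show that $k$ is moderate. Replacing $p$ by $pn_1$ and $n_i$ by $n_1^{-1}n_i$, at the cost of factors $Q^{O(\eta)}$ in \eqref{sparse}, we may assume $\Delta_S(p)\le Q^{-c}$.

For $s\in[0,S]$ the points $pn_iu_s$ and $pu_sn_i$ are negligibly close. So the functions $h_i(s)=f(pu_sn_i)$ on $[0,S]$ have means of modulus at least $\alpha/3$. By \eqref{vert}, the function $(n_if)\overline{(n_{i'}f)}$ is $Z$-invariant, and its Lipschitz norm is at most $Q^{O(\eta)}$. Hence the mean of $h_i\overline{h_{i'}}$ is $\approx\langle n_if,n_{i'}f\rangle$. Cauchy--Schwarz now gives
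\[
(k\alpha/3)^2\le k+k^2\alpha^2/18,
\]
so that $k\le18\alpha^{-2}$.
\end{proof}

\subsection{Clustering of orbits}\label{s42}

\begin{lem}\label{cluster}
Let $B$ be sparse, let $\fw$ be graded with distinguished element $E$, and let $l\in L$. Consider a family of pairs $(n,\iota)$, where $n\in N$ is moderate, $\iota$ is a lift with $\iota(E)\approx\su$, and $\Gamma ln$ returns to $B$ under $\iota$ up to scale $S$. The family splits into moderately many clusters such that, for two pairs in the same cluster,
\[
\phi(w):=\iota(w)^{-1}n^{-1}n'\iota'(w)\in N
\]
is moderate for all $w\in W_S$.
\end{lem}

\begin{proof}
The vector $\log\phi(w)$ is a polynomial of bounded degree in $\log w$. Since $E$ is central in $\fw$,
\begin{equation}\label{deriv}
\iota'(E)=\Ad(\phi^{-1})\iota(E)+\phi^{-1}\partial_E\phi .
\end{equation}
Fix $\ve$ so small that all $|\iota(E)-\su|\le Q^{-\ve}$. By subdividing the parameters $(n,\iota)$, split the family into $Q^{O(\ve)}$ classes within which $|\phi|\le1$ on $W_{Q^\ve}$.

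Suppose that within some class $\phi$ is moderate on $W_{S'}$, where $S'\ge Q^\ve$. Put $S''=\min(S,S'Q^{\eta'})$, with $\eta'$ small in terms of $\ve$. On $W_{S''}$, (F1) gives $|\phi|\le Q^{O(\eta')}$ and $|\phi^{-1}\partial_E\phi|\le Q^{O(\eta')-\ve}$. By \eqref{deriv}, $|\Ad(\phi)\su-\su|\le Q^{-\ve/2}$ there. So sparseness provides a moderate $D$ with the following property. For each $w\in W_{S''}$, the members of the class with $\Gamma ln\iota(w)\in B$ fall into at most $D$ groups, within which $|\phi(w)|\le D$.

Let $\alpha$ be an appreciable lower bound for the return proportions, and take any $k\ge2D\alpha^{-2}$ members of the class. By Cauchy--Schwarz, the number of ordered pairs in a common group has mean at least $(k\alpha)^2/D$ over $w\in W_{S''}$. So two distinct members share a group for a proportion at least $\alpha^2/(2D)$ of $w$. By (F1), their $\phi$ is bounded on $W_{S''}$ by a moderate number $D'$. A maximal $D'$-separated subfamily therefore has moderate size. Hence the class splits into moderately many subclasses within which $\phi$ is moderate on $W_{S''}$.

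After at most $1/\eta'$ steps we reach $S$, with $Q^{O(\ve)}$ classes. Since $\ve$ is arbitrary, for every large $R$ there is a partition into at most $R$ classes within which $|\phi|\le R$ on $W_S$. Now apply (P2).
\end{proof}

\subsection{The reduction}
Put $X_V=(\Gamma_L\ltimes V_\Z)\bs(L\ltimes V)$.

\begin{prop}\label{reduce}
There is a moderate horizontal map $q$ such that $q_*\nu_0$ charges a thin subset of $X_V$.
\end{prop}

\begin{proof}
Apply Lemma \ref{fourier} to $\nu_0$. We obtain $K$ and $f$, and may assume $\nu_0(f)=2\alpha>0$ with $\alpha$ appreciable.

Suppose that $(\fz/\fk)^L\ne0$. Then $|A_Sf|$ is invariant under a tame subgroup larger than $K$. For $S$ a small power of $Q$, Lemma \ref{erg} gives the contradiction
\[
2\alpha\approx|\nu_0(A_Sf)|\le\nu_0(|A_Sf|)\approx\mu(|A_Sf|)\approx0 .
\]
So $(\fz/\fk)^L=0$. As in Lemma \ref{erg}, there is a moderate horizontal map $q$ with $K\subset\ker q$. We now work modulo $K$.

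Let $S_1$ be a small power of $Q$. Let $B$ be the set where $\operatorname{Re}A_Sf\ge\alpha$ at all scales $1\le S\le S_1$. Cover greedily the times at which $xu_t\notin B$ by disjoint intervals of length at most $S_1$ on which $\operatorname{Re}f$ has mean at most $\alpha$. This gives $\nu_0(B)\ge\alpha-O(S_1/T)$.

Since $Z$ is larger than $K$, we have $\nu_0(\Delta_S)\approx\mu(\Delta_S)\approx0$ for large $S\le S_1$. Remove from $B$ the points at which some $\Delta_S$ exceeds a suitable moderate multiple of its $\nu_0$-mean. Then $\nu_0(B)$ is still appreciable, and $B$ is sparse by Lemma \ref{bessel}.

Let $B'$ be a typical subset of $B$. We claim that $q(B')$ is thin. Any negligible neighbourhood of $q(B')$ lies in some $q(B'^+)$. The points of $B'^+$ return to some $B^+$ up to some large scale $S$. Apply Lemma \ref{cluster} in each fibre of $\pi$. If two points lie in the same cluster, their images differ by a vector $v\in V$ such that $\exp(-sE)v$ is moderate for $|s|\le S$. Thus $|v|\lesssim1$ and $|Ev|\lesssim S^{-1}$. Since $E\ne0$ on $V$, each fibre of $q(B'^+)$ has measure $\lesssim S^{-1}$.
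\end{proof}

\section{Producing additional invariance}\label{extra}

From here to the end of Section \ref{descentsec} we take $G=L\ltimes V$, $\Gamma=\Gamma_L\ltimes V_\Z$ and $X=X_V$. The letter $E$ now denotes any fixed ergodic element, and $u_s=\exp(sE)$.

We write $V$ additively, with $l.v=lvl^{-1}$ and $\zeta v=[\zeta,v]$. A lift of $\fw$ has the form $\zeta\mapsto\zeta+\theta(\zeta)$, for a moderate cocycle $\theta:\fw\to V$. Conjugating $\fw$ by $v^{-1}$ gives the coboundary $\theta(\zeta)=\zeta v$. Sparseness depends only on $E$ and not on its lift, so we speak of \emph{$E$-sparse} sets. Let $V^E$ be the kernel of $E$, and $V^E_D$ its ball of radius $D$. Let $\sigma$ be the $L$-invariant probability measure on the zero section $\Gamma L$.

\subsection{Invariant measures}
We say that $\nu$ is \emph{invariant} under a moderate $\zeta\in\fg$ if $\nu(\zeta F)\approx0$ for all moderately smooth $F$. The set of such $\zeta$ is closed under brackets, moderate linear combinations and negligible perturbations.

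Let $\nu$ be admissible and invariant under a lift $\iota$. Using a coupling of $\pi_*\nu$ with $\mu_Y$, replace $\nu$ by a measure $\approx\nu$ which projects exactly to $\mu_Y$. By integration, $\nu\iota(w)\approx\nu$ for moderate $w$. By (P2), this holds on $W_{S_1^2}$ for some large $S_1$. Averaging over this box gives a measure $\approx\nu$ satisfying all the hypotheses on $\nu$ in Lemma \ref{rec}. We call such a measure \emph{normalized}.

\begin{lem}\label{vertical}
Let $\nu$ be admissible.
\begin{enumerate}
\item[(a)] $\sigma v\approx\mu$ for large $v\in V$.
\item[(b)] If $\nu$ is invariant under an appreciable $v\in V$, then $\nu\approx\mu$.
\item[(c)] If $\nu\not\approx\mu$ is invariant under $\zeta+\theta(\zeta)$ for all fixed $\zeta\in\fw$, with $\theta$ linear and moderate, then $\nu$ is invariant under a lift of $\fw$.
\end{enumerate}
\end{lem}

\begin{proof}
The only tame subgroups are $1$ and $V$. By Lemma \ref{fourier}, it suffices in (a) and (b) to test on a vertical character $f$. Then (a) follows from (F4) and (F5), as in Lemma \ref{decay}(c). For (b), note that $|A_S^vf|$ is a function on $Y$. If $S$ is a small power of $Q$, Lemma \ref{decay}(a) gives
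\[
|\nu(f)|\approx|\nu(A_S^vf)|\le\nu(|A^v_Sf|)\approx\mu(|A_S^vf|)\approx0 .
\]
In (c), taking brackets shows that $\nu$ is invariant under $\zeta\theta(\zeta')-\zeta'\theta(\zeta)-\theta([\zeta,\zeta'])\in V$. By (b) this vector is negligible. So $\theta$ is negligibly close to a cocycle.
\end{proof}

\begin{lem}\label{thin}
If $B$ is $E$-sparse and $D$ is moderate, then $BV_D^E$ is thin. Conversely, if an admissible measure invariant under a lift of $\R E$ charges a thin set $B$, then it charges an $E$-sparse subset of some $B^+$.
\end{lem}

\begin{proof}
By sparseness, for each $(BV^E_D)^+$ there is $\eta$ such that this set meets every plaque $pV^E_{Q^\eta}$ in a set of moderate volume. Since $V^E\neq0$, integrating over $p$ proves the first assertion.

For the second, we may assume that $\nu$ is normalized, that $\nu(B)$ is appreciable, and that $B$ lies over $Y_R$ with $R$ moderate. Let $B'$ be a typical subset, with return proportions at least $\alpha$. By thinness and (P2) there is a moderately smooth $F$ with $1_B\le F\le1$ and $\mu(F)\le\alpha/4$, supported within distance $1$ of $B$. Let $\bar F$ be its fibre average.

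For $p\in B'$ and large $S\le S_1$ we have $A_SF(p)\ge\alpha$ and $A_S\bar F(p)\approx\mu(F)$. As in Lemma \ref{fourier}, $F-\bar F$ is within $\alpha/4$ of a sum of moderately many vertical characters. So Lemma \ref{bessel} applies to $B'$.
\end{proof}

\subsection{Lifts are conjugates}
Suppose that an ergodic $E$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $H$, and that the eigenspace decomposition of $\ad H$ is $\fl=\bigoplus_{i=-2}^2\fl_i$. We then call $\fw=\fl_1\oplus\fl_2$, with distinguished element $E$, a \emph{horospherical} graded subalgebra.

\begin{lem}\label{split}
Let $\fw$ be $\R E$ or horospherical. Let $\nu$ be admissible and invariant under a lift $\theta$ of $\fw$, and suppose that $\nu$ charges a thin set. Then there is a moderate $v$ with $\theta(\zeta)\approx\zeta v$ for fixed $\zeta\in\fw$. Consequently $\nu v^{-1}$ is invariant under $\fw$ itself.
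\end{lem}

\begin{proof}
By Lemma \ref{thin} we may assume that $\nu$ is normalized and that $\nu(B)$ is appreciable, with $B$ an $E$-sparse set. Let $B'$ be typical, up to a large scale $S$. Let $H_0\in\fl$ be a fixed element normalizing each $\fw_i$. For $0\le t\le S^{-1/2}$ put $h_t=\exp(tH_0)$, and let $\theta_t$ be the cocycle of the lift $h_t^{-1}\iota(W)h_t$. The points of $B'h_t$ return to a common $B^+$ under this lift.

Since $\mu_Y(\pi B')$ is appreciable, some $y\in Y$ belongs to $\pi(B')h_t$ for an appreciable proportion of $t$. Choose a point of $B'h_t$ over $y$ for each such $t$, and apply Lemma \ref{cluster}. Some cluster contains $t,t'$ with $|t-t'|\gtrsim S^{-1/2}$. Differentiating their polynomial $\phi$ at the identity gives
\[
\theta_{t'}(\zeta)-\theta_t(\zeta)=\zeta\phi(1)+\partial_\zeta\phi(1),\qquad|\partial_\zeta\phi(1)|\lesssim S^{-1}.
\]
Dividing by $t'-t$, we find that $H_0\cdot[\theta]\approx0$ in $H^1(\fw,V)$.

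It remains to check that no non-zero class is killed by all such $H_0$. If $\fw=\R E$, then $H^1=\operatorname{Hom}(\R E,V/EV)$. The neutral element of an $\mathfrak{sl}_2$-triple acts on this space with eigenvalues at most $-2$.

If $\fw$ is horospherical, we use Kostant's theorem \cite[Theorem 5.14]{Ko}. It says that the highest weights of the $\fl_0$-module $H^1(\fw,V)\otimes\mathbb C$ have the form $s(\omega+\varrho)-\varrho$. Here $\omega$ is a highest weight of $V\otimes\mathbb C$, $s$ is a simple reflection, and $\varrho$ is half the sum of the positive roots. These weights are non-zero, because $\omega+\varrho$ is dominant and $s\varrho$ is not.
\end{proof}

\subsection{Shearing}
For the rest of this section, $\fw$ is a graded subalgebra with
\begin{equation}\label{cent}
[E,\fw]=0,\qquad\fw\subset[E,\fl].
\end{equation}
Its distinguished element need not be $E$. Let $\nu$ be normalized for $u_s$ up to a large scale $S_1$, and let $B$ be $E$-sparse with $\nu(B)$ appreciable. Put $C_0=3\dim V+1$.

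\begin{lem}\label{shear}
Let $\rho$ be large and $\rho^{C}\le S\le S_1$, with $C$ a sufficiently big constant. For a suitable appreciable $\alpha$, the set $B^*$ of $p\in B$ with the following property has appreciable measure. For a proportion at least $\alpha$ of $\zeta\in\fw_\rho$, there is a polynomial $P:[0,1]\to V^E$ of degree at most $\dim V$, with $|P|\le\rho^{C_0}$, such that
\[
d\bigl(p\,u_{\tau S}\exp(\tau\zeta)P(\tau),\,B\bigr)\le S^{-1/2}
\]
for a proportion at least $\alpha$ of $\tau\in[0,1]$.
\end{lem}

\begin{proof}
Fix a linear map $\zeta\mapsto\hat\zeta\in\fl$ with $[\hat\zeta,E]=\zeta$, and put $r_\zeta=\exp(\hat\zeta/S)$. By \eqref{cent},
\begin{equation}\label{drift}
u_{-s}r_\zeta u_s=\exp\bigl((\hat\zeta+s\zeta)/S\bigr).
\end{equation}
For $\zeta\in\fw_\rho$ and $|s|\le S_0:=S\rho^{-3}$, this is within $O(1/\rho)$ of the identity. Let $B'\subset B$ be typical. Then all points $pr_\zeta^{-1}$ with $p\in B'$ return to a common $B^+$ up to scale $S_0$. By Lemma \ref{cluster}, those lying in any one fibre form moderately many clusters.

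Let $\nu_y$ be the conditional measures of $\nu$ over $Y$. Choose $y\in Y$, $\zeta\in\fw_\rho$ and $t,t'\in[0,1]$ independently and uniformly. Then choose $p$ and $p'$ independently, according to $\nu_{yr_{t\zeta}}$ and $\nu_{yr_{t'\zeta}}$. The point $p$ has law $\nu$ and is independent of $(\zeta,t,t')$. By Cauchy--Schwarz, with appreciable probability $p,p'\in B'$ and the points $pr_{t\zeta}^{-1}$, $p'r_{t'\zeta}^{-1}$ lie in the same cluster. We may fix $t,t'$, with $|t-t'|$ appreciable, so that this remains true.

On this event put $\zeta'=(t'-t)\zeta$. Then $p'=pr_{\zeta'}v$, where $v(s)=u_{-s}.v$ is moderate for $|s|\le S_0$. Hence $|v(s)|\le\rho^{C_0}$ on $[0,S]$, and $|Ev(s)|=|\dot v(s)|\ll\rho^{C_0}/S$ there. Let $P(\tau)$ be the orthogonal projection of $v(\tau S)$ to $V^E$. By \eqref{drift}, $p'u_{\tau S}$ is within $\rho^{O(1)}/S$ of $pu_{\tau S}\exp(\tau\zeta')P(\tau)$. Now $p'$ returns to $B$, and the map $\zeta\mapsto\zeta'$ has appreciable Jacobian. The lemma follows.
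\end{proof}

\subsection{A low-degree test}

\begin{lem}\label{test}
Let $I\subset\R^k$ be a fixed box. For $z\in I$ let $\Sigma_z\subset V^E$ be covered by moderately many unit balls. For each line $\ell$ let $P_\ell:\ell\to V^E$ be a polynomial of degree at most $d$, with $d$ fixed. Suppose that $P_\ell(z)\in\Sigma_z$ with appreciable probability, when $z\in I$ and the direction of $\ell\ni z$ are uniformly random. Then there is a polynomial $P:\R^k\to V^E$ of bounded degree which lies within a moderate distance of $\Sigma_z$ for an appreciable set of $z$.
\end{lem}

\begin{proof}
Take $k$ independent random lines through a random $z$. By H\"older's inequality, with appreciable probability all $k$ values at $z$ lie in $\Sigma_z$ and in the same unit ball. Fix $k$ directions, with appreciable determinant, for which this holds on an appreciable set $J$ of points $z$. Use them as coordinate axes. We obtain functions $P^1,\dots,P^k$ which agree up to $O(1)$ on $J$, with $P^i$ polynomial in $z_i$.

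Suppose that $P$ is polynomial in $z_1,\dots,z_i$ and is within a moderate distance of $P^1$ on an appreciable set $J_i\subset J$. For $i=1$ take $P=P^1$. Write $z(t)$ for $z$ with its $(i+1)$st coordinate replaced by $t$. By H\"older's inequality there are appreciably separated $t_0,\dots,t_d$ such that
\[
J_{i+1}=\{z\in J_i:\ z(t_0),\dots,z(t_d)\in J_i\}
\]
has appreciable measure. Replace $P$ by its Lagrange interpolant in $z_{i+1}$ at these nodes. The new function is polynomial in $z_1,\dots,z_{i+1}$. Interpolation reproduces $P^{i+1}$, so on $J_{i+1}$ the new function is within a moderate distance of $P^{i+1}$, and hence of $P^1$. Continue up to $i=k$.
\end{proof}

\begin{prop}\label{newinv}
There are a moderate $D$ and an admissible measure $\nu_1$, invariant under a lift of $\fw$, which charges $BV_D^E$.
\end{prop}

\begin{proof}
Let $S$ be a small power of $S_1$. Then let $\rho$ be so small a power of $Q$ that Lemma \ref{shear} applies, and that sparseness controls vectors of length $\rho^{O(1)}$ for the $2S^{-1/2}$-neighbourhood $B^+$ of $B$. After removing a set of negligible measure from $B$, we may assume that the uniform measure on $\pi(p)W_{\sqrt\rho}$ is $\approx\mu_Y$ for all $p\in B^+$.

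Form $B^*$ at scale $S$. Apply Lemma \ref{shear} again, to $B^*$ at scale $S_1$, and fix a point and an appreciable $\tau$ by Fubini. We obtain $p_1\in X$ such that, for an appreciable proportion of $w\in W_\rho$, there is $v_w\in V^E_{\rho^{C_0}}$ with $d(p_1wv_w,B^*)\le S_1^{-1/2}$.

Now use the defining property of $B^*$, and the fact that $u_s$ commutes with $W$ and $V^E$. For an appreciable proportion of $(w,\zeta,\tau)$ we get
\[
p_1u_{\tau S}\,w\exp(\tau\zeta)\,\bigl(\exp(-\tau\zeta).v_w+P_{w,\zeta}(\tau)\bigr)\in B^+ .
\]
The last factor is a $V^E$-valued polynomial in $\tau$, of size $\rho^{O(1)}$. The curves
\[
\tau\mapsto\bigl(\tau,\log(w\exp\tau\zeta)\bigr)=\bigl(\tau,\ \log w+\tau(\zeta+\tfrac12[\log w,\zeta])\bigr)
\]
are straight lines. After dilating $\fw_\rho$ to unit size, they form an appreciable set of lines. By sparseness, the sets
\[
\Sigma_{(\tau,\log w)}=\{v\in V^E:\ |v|\le\rho^{O(1)},\ p_1u_{\tau S}wv\in B^+\}
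\]
are covered by moderately many unit balls. Apply Lemma \ref{test}, and then fix $\tau$. We obtain $p_2\in X$, a moderate $D$, and a polynomial $P:W\to V^E$ of bounded degree, such that $p_2wP(w)\in B^+V_D^E$ on a set $J\subset W_{C\rho}$ of appreciable proportion.

The left logarithmic derivative of $w\mapsto wP(w)$ in the direction $\zeta$ is $\zeta+\theta_w(\zeta)$, where $\theta_w(\zeta)=\zeta P(w)+\partial_\zeta P(w)$ is polynomial in $w$. Put $m=1+\sup_{W_{C\rho}}\|\theta_w\|$. By (F1) we may shrink $J$ so that $1+\|\theta_w\|\gtrsim m$ on $J$. Choose $w_0\in J$ such that $J$ has appreciable proportion in $w_0W_{\sqrt\rho}$. On this smaller box, $\|\theta_w-\theta_{w_0}\|\ll m\rho^{-1/2}$.

Let $\nu_1$ be the image of the uniform measure on $w_0W_{\sqrt\rho}$ under $w\mapsto p_2wP(w)$. It is admissible and charges the thin set $BV_D^E$, so $\nu_1\not\approx\mu$. Integration by parts over the box shows that $\nu_1$ is invariant under $m^{-1}(\zeta+\theta_{w_0}(\zeta))$ for fixed $\zeta\in\fw$. If $m$ were large, $\nu_1$ would be invariant under an appreciable vector of $V$, contrary to Lemma \ref{vertical}(b). So $m$ is moderate, and Lemma \ref{vertical}(c) completes the proof.
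\end{proof}

\section{The horospherical case}\label{horo}

For $M\in\Z^+$, the map $lv\mapsto l(Mv)$ induces an endomorphism $p\mapsto Mp$ of $X$, which commutes with $L$. If $M$ is moderate, it takes thin sets to thin sets.

Call a graded subalgebra $\fw$ \emph{rigid} if it has the following property. Whenever an admissible measure invariant under a lift of $\fw$ charges a thin set $B$, there are moderate $M\in\Z^+$ and $v\in V$ such that $\sigma v$ charges $MB$.

\begin{prop}\label{hororigid}
Every horospherical graded subalgebra is rigid.
\end{prop}

\begin{proof}
By Lemmas \ref{split} and \ref{thin} we may assume that $\nu$ is normalized for $W$ itself, up to a large scale $S^2$, and that $B$ is $E$-sparse with $\nu(B)$ appreciable. Let $B'\subset B$ and $B''\subset B'$ be typical subsets. Put $a_R=\exp((\log R)H)$ and $a=a_S$, so that $W_R=a_RW_1a_R^{-1}$.

Decompose $V=\bigoplus V_i$ into irreducible real $L$-modules, and let $m_i\ge0$ be the top eigenvalue of $H$ on $V_i$. Put
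\[
\cN=\Bigl\{\sum v_i:\ v_i\in V_i,\ |v_i|\le S^{-m_i}\Bigr\}.
\]
We claim that
\begin{equation}\label{bowen}
\begin{gathered}
w^{-1}.v\text{ is moderate on }W_S\\
\Longleftrightarrow\quad a^{-1}.v\in D\cN\text{ for some moderate }D.
\end{gathered}
\end{equation}
The first condition says that $aw^{-1}a^{-1}.v$ is moderate on $W_1$. So it suffices to show, for $0\ne v_i\in V_i$, that the top weight component of $w.v_i$ does not vanish identically on $W$. If it did, it would vanish on $\exp(\fl_{\le0})W$, and hence on $L$. This contradicts irreducibility.

\emph{Step 1: a short list on each stable plaque.} Let $\mathcal P_\beta$ be the $\beta$-ball in $\exp(\fl_{\le0})$. For $l\in L$ put
\[
\Xi_\beta(l)=\{\xi\in V/V_\Z:\ \Gamma\xi lb\in B'a\ \text{ for some }b\in\mathcal P_\beta\}.
\]
First let $\beta$ be negligible. For $\xi\in\Xi_\beta(l)$, the point $p=\Gamma\xi la^{-1}$ satisfies $pr\in B'$, where $r=aba^{-1}$. For $1\le R\le S$ we have $a_R^{-1}ra_R\in\mathcal P_{O(\beta)}$. So for $w'\in W_R$ we can write $rw'=wr'$, with $w\in W_{2R}$ and $r'\in\mathcal P_{O(\beta)}$. The map $w'\mapsto w$ is injective, with Jacobian $\asymp1$. Hence $p$ returns to $B^+$ up to scale $S$.

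By Lemma \ref{cluster} and \eqref{bowen}, there is a moderate $D$ such that every $\Xi_\beta(l)$ is covered by $D$ translates of $D\,l.\cN$. By (P2), the same holds for some small appreciable $\beta$, which we keep from now on.

\emph{Step 2: one cluster over a ball.} Choose a ball $\Omega\subset L$, with moderate centre $l_0$ and radius $c\beta$, over which $B''a$ has appreciable $\nu a$-measure. Let $\Gamma\xi l\in B''a$ with $l\in\Omega$. Then $\Gamma\xi lw\in B'a$ for an appreciable proportion of $w\in W_{c\beta}$. Writing $lw=l_0w_0b$ with $w_0\in W_1$ and $b\in\mathcal P_\beta$, we see that $\xi\in\Xi_\beta(l_0w_0)$ for an appreciable set of $w_0$.

Fix $w_0$ by Fubini, and use Step 1. We obtain $\xi_0\in V$, a moderate $D$, and a set $\mathcal C\subset B''a$ of appreciable $\nu a$-measure, with
\[
\mathcal C\subset\{\Gamma\xi l:\ l\in\Omega,\ \xi\in\xi_0+D\cN\}.
\]

\emph{Step 3: the cluster is torsion.} The measure $\nu a$ is normalized up to scale $S$. Take a point $\Gamma\xi l$, written as above, in a typical subset of $\mathcal C$. Each $w$ with $\Gamma\xi lw\in\mathcal C$ gives $\gamma_w\in\Gamma_L$ such that
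\begin{equation}\label{returns}
\gamma_wlw\in\Omega,\qquad(\gamma_w-1).\xi\in V_\Z+2D\cN .
\end{equation}
We claim that for large $R\le S$, the $\gamma_w$ with $w\in W_R$ have no common non-zero fixed vector.

Otherwise they fix a non-zero rational vector. This vector generates $V$ as an $L$-module, so it has a non-zero component in some $V_i$ on which $E\ne0$. Thus the $\gamma_w$ fix a unit vector $v_i\in V_i$. For each returning $w$ we have $w^{-1}l^{-1}.v_i=(\gamma_wlw)^{-1}.v_i$, which is moderate. By (F1), the polynomial $w\mapsto w^{-1}l^{-1}.v_i$ is moderate on $W_R$, and its derivative along $E$ is negligible. So all the points $l'=\gamma_wlw\in\Omega$ satisfy $E(l'^{-1}.v_i)\approx0$. Since $V_i$ is irreducible, (F4) shows that these points lie in a set not charged by $\mu_Y$. This contradicts the equidistribution of $\Gamma_LlW_R$, and proves the claim.

By (P2), the claim also holds for some moderate $R$. So there are boundedly many moderate elements $\gamma_k$ satisfying \eqref{returns} and having no common non-zero fixed vector. Let $\mathcal A$ be the $\Q$-algebra generated by $\Gamma_L$ in $\operatorname{End}(V_\Q)$. It is simple, by Borel density. Hence the left ideal generated by the $\gamma_k-1$ is all of $\mathcal A$. By (F5) we can write
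\[
M=\sum_kb_k(\gamma_k-1),
\]
with $M\in\Z^+$ moderate and with moderate $b_k\in\mathcal A$ preserving $V_\Z$. The $b_k$ also preserve each $V_i$. So \eqref{returns} gives $M\xi\in V_\Z+D'\cN$, with $D'$ moderate.

Put $p=\Gamma\xi la^{-1}\in B''$. By \eqref{bowen} we have $Mp=\Gamma la^{-1}v$, where $w^{-1}.v$ is moderate on $W_S$. Thus $w^{-1}.v\approx v$ on $W_{\sqrt S}$. Since $p$ is typical, the uniform measure on $M(pW_{\sqrt S})$ is $\approx\sigma v$, and it gives appreciable mass to $MB$.
\end{proof}

\section{General orbits}\label{final}

\subsection{Descent to one-parameter subgroups}\label{descentsec}

\begin{lem}\label{descent}
Suppose that some rigid $\fw$ satisfies \eqref{cent}. Let $\nu$ be admissible and invariant under $E+\theta$, with $\theta\in V$ moderate, and suppose that $\nu$ charges a thin set $B$. Then there are moderate $M,v$ with $Ev\approx M\theta$, such that $MB$ meets $\Gamma Lv$ and $\sigma v$ charges $MB$. In particular, $\R E$ is rigid.
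\end{lem}

\begin{proof}
The conclusion for $B^+$ implies the conclusion for $B$, after a negligible change of $v$. So by Lemmas \ref{split} and \ref{thin} we may assume that $\theta=0$, that $\nu$ is normalized, and that $B$ is $E$-sparse with $\nu(B)$ appreciable.

Let $B'\subset B$ be typical. By Proposition \ref{newinv} and the rigidity of $\fw$, there are moderate $M,v_1,D$ such that $\sigma v_1$ charges $M(B'V_D^E)$. The points of this set return, under $u_s$, to the thin set $M(BV_D^E)$. Hence, for $S$ a small power of $Q$, this thin set is charged by
\[
\frac1S\int_0^S\sigma v_1u_s\,ds=\frac1S\int_0^S\sigma(u_{-s}.v_1)\,ds .
\]
If $Ev_1$ were appreciable, (F1) would show that $u_{-s}.v_1$ is large outside a negligible proportion of $s$. The average would then be $\approx\mu$ by Lemma \ref{vertical}(a), which is impossible. So $Ev_1\approx0$.

Some point of $M(B'V^E_D)$ is negligibly close to $\Gamma Lv_1$. Therefore some $p\in B'$ satisfies $Mp\in\Gamma Lv$, with $v$ moderate and $Ev\approx0$. For $S$ a small power of $Q$, the uniform measure on $\{M(pu_s):0\le s\le S\}$ is $\approx\sigma v$, and it gives appreciable mass to $MB$.
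\end{proof}

\begin{prop}\label{allE}
The conclusion of Lemma \ref{descent} holds for every ergodic $E$.
\end{prop}

\begin{proof}
We construct an element $E'$ separately in each real simple factor of $\fl$, taking $E'=0$ where $E$ vanishes. In each other factor, choose a neutral element $H$ for $E$. Choose a maximal split torus whose Lie algebra contains $H$, and an ordering for which $H$ is dominant. Let $E'\ne0$ lie in the root space of the highest restricted root $\beta$.

Then $E'$ lies in the top eigenspace of $\ad H$, so $[E,E']=0$ and $E'\in[E,\fl]$. Moreover $E'$ belongs to an $\mathfrak{sl}_2$-triple with neutral element $\beta^\vee$. The eigenvalues of $\ad\beta^\vee$ lie in $[-2,2]$, because $\beta$ is a longest root.

The resulting element $E'\in\fl$ is ergodic. It is the distinguished element of a horospherical $\fw$, which satisfies \eqref{cent} with respect to $E'$. By Proposition \ref{hororigid} and Lemma \ref{descent}, $\R E'$ is rigid. Since $\R E'$ satisfies \eqref{cent} with respect to $E$, Lemma \ref{descent} applies to $E$.
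\end{proof}

\subsection{Proof of Theorem \ref{main}}
We return to the original space and flow, with $x=\Gamma g$ satisfying \eqref{ass}. Take $q$ from Proposition \ref{reduce}, and write $dq(\su)=E+\theta$. The measure $q_*\nu_0$ is admissible and invariant under $E+\theta$. It gives an appreciable mass $\alpha$ to a thin set $B\subset X_V$.

For $M\in\Z^+$ let $Mq$ be the horizontal map whose differential on $\fn$ is $M$ times that of $q$. For $\xi\in V_\Z$ put $v_{M,\xi}(t)=\mathsf v(\xi\,(Mq)(gu_t))$. This is a polynomial in $t$, and $\dot v_{M,\xi}=M\theta-Ev_{M,\xi}$. Let $\mathcal T(R,\delta)$ be the set of $t\in[0,T]$ for which
\[
|v_{M,\xi}(t)|\le R\quad\text{and}\quad|\dot v_{M,\xi}(t)|\le\delta\qquad\text{for some }M\le R,\ \xi\in V_\Z .
\]
We claim that $|\mathcal T(R,\delta)|/T$ is negligible if $R$ is moderate and $\delta$ is negligible.

It suffices to treat one moderate $M$. Put $P_\xi=|v_{M,\xi}|^2/R^2+|\dot v_{M,\xi}|^2/\delta^2$. For a moderate $D>2$, consider the components $J$ of the sets $\{t\in[0,T]:P_\xi(t)\le D\}$. By \eqref{ass}, $S_{x,Mq}(T)$ is large, so no component is all of $[0,T]$. Thus $\sup_JP_\xi=D$, and (F1) gives
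\[
|\{t\in J:P_\xi(t)\le2\}|\ll D^{-c}|J| .
\]
Choose a subfamily of these intervals with the same union and with overlap at most $2$. Outside a set of measure $O(D^{-c}T)$, each time $t$ with $P_\xi(t)\le2$ then lies in an interval belonging to some $\xi'\ne\xi$.

At such a time, write $\pi(xu_t)=\Gamma_Ll$. Subtracting the two polynomials gives $0\ne k\in V_\Z$ with
\[
|l^{-1}.k|\le2DR,\qquad|E(l^{-1}.k)|\le2D\delta .
\]
Let $R'$ be moderate. Over $Y_{R'}$ there are moderately many possible $k$, all of moderate height. Each generates $V$, so by (F5) the function $l\mapsto E(l^{-1}.k)$ has appreciable norm. By (F4), (F2) and admissibility, these times have proportion $O(R'^{-c})$. Since $D$ and $R'$ are arbitrary moderate numbers, the claim follows.

By (P2), for each fixed $i\in\Z^+$ there is a large $R_i$ such that $\mathcal T(R_i,Q^{-1/i})$ has negligible proportion. Let $i_0\to\infty$ sufficiently slowly along the ultrafilter. Then
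\[
\mathcal T=\bigcup_{i\le i_0}\mathcal T(R_i,Q^{-1/i})
\]
has proportion at most $\alpha/2$. So $q_*\nu_0$ charges the thin set $B\cap\{q(xu_t):t\in[0,T]\setminus\mathcal T\}$.

By Proposition \ref{allE}, there are $t\in[0,T]\setminus\mathcal T$, a moderate $M$ and $\xi\in V_\Z$ such that $v_{M,\xi}(t)$ is moderate and $\dot v_{M,\xi}(t)\approx0$. But then $t\in\mathcal T(R_i,Q^{-1/i})$ for some fixed $i$. This contradiction proves the theorem. \qed

\subsection{Proofs of the corollaries}
By smoothing and (F2), a polynomial bound for smooth test functions gives one for $\cD_Y$. In Corollary \ref{cor1} we have $\cD_Y(y,T)\ll(\mathcal Y(y\mathrm a_T)/T)^c$, by \cite{Bu} in the compact case and by \cite[Theorem 1]{St1} otherwise. In Corollary \ref{cor2}, if (3) fails then $\cD_Y(\pi(x),T)\ll R^{-c}$ by \cite[Theorem 1.2]{LMWY}. For Corollary \ref{cor3}, apply \eqref{meanY} and the Borel--Cantelli lemma along $T=k^A$, $k\in\Z^+$, with $A$ sufficiently big, and interpolate. This gives $\cD_Y(y,T)\ll_yT^{-c}$ for almost every $y$. In each case the assertion now follows from Theorem \ref{main}. \qed

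\end{document}
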